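\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,relsize}
\usepackage[bbgreekl]{mathbbol}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Prism}{{\mathlarger{\mathbbl{\Delta}}}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
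\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bM}{\mathbb M}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Ainf}{\mathbf A_{\mathrm{inf}}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\pd}{\mathrm{pd}}
\newcommand{\tf}{\mathrm{tf}}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Strat}{Strat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HIG}{HIG}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Hodge--Tate crystals of higher level]{$p$-adic Simpson correspondence via Hodge--Tate crystals of higher level}
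\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fX$ be a quasi-compact $p$-adic formal scheme over $\cO_K$ with smooth generic fiber $X$ and arbitrary special fiber. We consider rational crystals on $(\fX)_\Prism$ modulo the Frobenius twist $\varphi^n(I)$ of the prismatic ideal. We prove that the colimit over $n$ of these categories is the category of \emph{all} generalised representations on $X$, compatibly with cohomology. This holds over $p$-adic fields and over $\mathbb C_p$, and the smoothness of $X$ cannot be dropped. For smooth $\fX$ over a $p$-adic field, each level embeds fully faithfully, and we determine its image in terms of Sen weights. Level $0$ gives the inverse Simpson functor of Min and Wang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}

The prismatic site of Bhatt and Scholze \cite{BS22} links the two sides of the $p$-adic Simpson correspondence. Let $\fX$ be a smooth formal scheme over the integers of a $p$-adic field, with generic fiber $X$. Min and Wang \cite[Thm.~1.1]{MW} identified the rational Hodge--Tate crystals on $\fX$ with the enhanced Higgs bundles on $X$. They also showed that restriction to perfect prisms embeds these crystals fully faithfully into the generalised representations on $X$. Their theorem needs good reduction, and it only reaches generalised representations whose Sen weights are close to integers.

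We remove both restrictions without changing $\fX$ or its prismatic site. What changes is the coefficient sheaf: we replace $A/I$ by the rings in the tower
\[A/I\xrightarrow{\varphi}A/\varphi(I)A\xrightarrow{\varphi}A/\varphi^2(I)A\to\cdots.\]
On a perfect prism this tower is constant, so a crystal over any of its terms still defines a generalised representation. We show that every generalised representation arises in this way, from any formal model.

\subsection{Main result}
The field $K$ is either discretely valued with perfect residue field (the \emph{arithmetic case}) or a perfectoid extension of $\Qp(\zeta_{p^\infty})$ (the \emph{geometric case}). Further notation is collected in \S\ref{Notations}.

\subsubsection{Statement of main result}
For a bounded prism $(A,I)$, let $\cB_n(A)$ be the Banach algebra obtained from $A/\varphi^n(I)A$ by killing the $p$-power torsion, completing $p$-adically and inverting $p$. We call a crystal of finite projective $\cB_n$-modules a \emph{Hodge--Tate crystal of level $n$}, and write $\Vect((\fX)_\Prism,\cB_n)$ for their category. Since $\cB_0=\overline\cO_\Prism[\frac1p]$, the crystals of level $0$ are the rational Hodge--Tate crystals. A crystal $\bM$ of level $n$ gives crystals $\bM_m=\bM\otimes_{\cB_n}\cB_m$ for $m\ge n$, and a generalised representation $\Res(\bM)\in\Vect(X_v)$.

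\begin{thm}[Theorems \ref{Thm-Global}, \ref{Thm-Singular} and \ref{Thm-Level}]\label{Main}
Let $\fX$ be a quasi-compact separated $p$-adic formal scheme, topologically of finite presentation over $\cO_K$, with generic fiber $X$.
\begin{enumerate}
\item Assume that $X$ is smooth. Then
\[\Res:\varinjlim_n\Vect((\fX)_\Prism,\cB_n)\to\Vect(X_v)\]
is an equivalence of tensor categories, functorial in $\fX$. For every crystal $\bM$ and every $i$, the natural map
\begin{equation}\label{Equ-Comparison}
\varinjlim_m H^i((\fX)_\Prism,\bM_m)\to H^i(X_v,\Res(\bM))
\end{equation}
is an isomorphism.
\item Assume that $X$ is not smooth. Then there is a crystal of rank one on some affine open of $\fX$ for which \eqref{Equ-Comparison} fails to be injective in some degree.
\item Assume that we are in the arithmetic case and that $\fX$ is smooth over $\cO_K$. Then for each $n\geq0$ the functor $\Res$ is fully faithful on $\Vect((\fX)_\Prism,\cB_n)$ and preserves cohomology. Its essential image consists of the generalised representations whose Sen weights at all classical points lie in
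\[\bZ+\frac{1}{p^nE'(\pi)}\,\mathfrak m_C .\]
\end{enumerate}
\end{thm}

In (1) the model need not be flat, normal or a local complete intersection. In the arithmetic case, \cite[Thm.~3.3]{MW} identifies $\Vect(X_v)$ with the category $\HIG_{G_K}(X_C)$ of $G_K$-Higgs bundles on $X_C$. Hence for every model of a smooth $X$ we get equivalences
\[\varinjlim_n\Vect((\fX)_\Prism,\cB_n)\simeq\Vect(X_v)\simeq\HIG_{G_K}(X_C).\]
For smooth $\fX$, the category $\HIG_*^{\rm nil}(X)$ of enhanced Higgs bundles is the first step of the exhaustive filtration
\[\HIG^{\rm nil}_*(X)\simeq\Vect((\fX)_\Prism,\cB_0)\subset\Vect((\fX)_\Prism,\cB_1)\subset\cdots\subset\Vect(X_v).\]

\begin{rmk}
The closest earlier results are the following.
\begin{enumerate}
\item For $n=0$, part (3) is known. Full faithfulness is due to Min--Wang. Ansch\"utz--Heuer--Le Bras proved it for perfect complexes \cite{AHLB1} and found the essential image \cite{AHLB2}. Gao--Min--Wang \cite{GMW} treat semi-stable models and de Rham coefficients, and Qu--Yu \cite{QY} treat a class of syntomic models over $\cO_C$. All these correspondences concern small objects.
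\item For smooth $\fX$ in the arithmetic case, \cite[\S1.5]{AHLB2} reaches all generalised representations by using Galois-equivariant crystals on $\fX_{\cO_L}$ for growing $L/K$. This uses the growth of the different of $L$, which is not available over $\mathbb C_p$.
\item Non-small objects can also be described on the generic fiber, through the Simpson gerbe of Bhatt--Zhang (see \cite[\S4]{Bha}) or the analytic Hodge--Tate stack of Ansch\"utz--Le Bras--Rodr\'iguez Camargo--Scholze \cite{ALRS}. The latter is built from a new, analytic notion of prism, and gives an equivalence for perfect complexes on smooth partially proper spaces. Theorem \ref{Main} says that, for vector bundles, the ordinary prismatic site of a single arbitrary model is enough. We use neither theory.
\end{enumerate}
\end{rmk}

\begin{rmk}
For a non-smooth model we do not determine the image of a fixed level. Nor do we describe the higher levels by Higgs bundles with a Sen operator on $X$ itself. Already for a point, not every endomorphism of a $K$-vector space need be a Sen operator \cite[Thm.~7]{Sen}.
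\end{rmk}

\subsubsection{Local constructions}
Locally, $\fX$ is cut out in a torus by equations $f_i$, and crystals are equivariant modules on envelopes in which the $f_i$ become divisible by a generator $d$ of $I$. For a bad model we cannot compute these envelopes. However, at level $n$ the elements $\varphi^n(f_i/d)$ behave like fiber coordinates on a torsor under the normal bundle of $X$. The formula for the $n$-th ghost component confines them to an explicit affinoid tube $\Sp\cT_n$ of radius $|p|^n$. Conversely, because $X$ is smooth, every point of a slightly thinner tube comes from a prism. This gives maps
\[\cT_n\to\cB_n(D)\to\cT_{n+c}\]
for each of our envelopes $D$, with $c$ independent of $n$ and $D$ (Proposition \ref{Prop-Sandwich}). So the colimit over $n$ can be computed from smooth affinoids, where it is handled by the Poincar\'e lemma and toric decompletion.

Several ingredients are borrowed. The tower $A/\varphi^n(I)$ underlies the perfection of a prism in \cite{BS22} and is studied in \cite{Ish}. The Witt vector description of divided powers is due to Drinfeld \cite{Dri} and Bhatt--Lurie \cite{BL}. Crystals are related to Galois actions on $q$-de Rham prisms in \cite{BL,MT,Pen}. Expansion around algebraic approximations of a period is the method of Berger--Colmez \cite[\S4]{BC}.

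\subsubsection{Sen operators}
For smooth $\fX$, after a finite \'etale cover of $X$, crystals of level $n$ become representations of a divided power neighbourhood of $1$ in $\mathbb G_a^{\dim X}\rtimes\mathbb G_m$. This is the group underlying the calculations of \cite[\S4]{MW}, with its radius multiplied by $|p|^n$. Part (3) then follows from part (1) and a convergence criterion for the Sen operator.

\subsection{Organization}
Section \ref{Sec-Recollection} states the results on decompletion and Lie algebra cohomology that we need. Section \ref{Sec-Local} compares crystals with representations over tubes. Parts (1) and (2) of Theorem \ref{Main} are proved in \S\ref{Sec-Global}, and part (3) in \S\ref{Sec-Sen}.

\subsection{Conventions and Notations}\label{Notations}
In the arithmetic case, $K$ is complete of mixed characteristic $(0,p)$ with residue field $\kappa$. We put $F=W(\kappa)[\frac1p]$ and fix a uniformizer $\pi$ with minimal polynomial $E$ over $F$. In the geometric case we put $F=K$. In both cases $C$ is a completed algebraic closure of $K$, $\mathfrak m_C\subset\cO_C$ is the maximal ideal, $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$, and $F_n=F(\zeta_{p^{n+1}})$. We write $\|\cdot\|$ for spectral seminorms. For a $\Qp$-Banach algebra $B$ and variables $w=(w_1,\dots,w_k)$, put
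\[B\{w\}_\pd=\Big\{\sum_\alpha b_\alpha w^\alpha/\alpha!\ \Big|\ b_\alpha\in B,\ b_\alpha\to0\Big\}.\]

\begin{convention}
For a cosimplicial ring $B^\bullet$, we write $\Strat(B^\bullet)$ for the category of finite projective $B^0$-modules with a descent datum. The cohomology of such an object is that of its cosimplicial module. Both commute with filtered colimits in $B^\bullet$. We write $\Rep_G(B)$ for the category of finite projective $B$-modules with a continuous semi-linear action of $G$. Homogeneous $k$-cochains on $G$ are viewed as functions on $G^k$ by setting the first argument equal to $1$.
\end{convention}

\begin{convention}\label{Conv-v}
A \emph{generalised representation} is a vector bundle on the $v$-site $X_v$; these form the category $\Vect(X_v)$. The pro-\'etale site gives the same category. On an affinoid perfectoid space, such a bundle is a finite projective module and has no higher cohomology (\cite[Thm.~3.5.8]{KL}, \cite[\S17.1]{SW}). So if $\Spa(S,S^+)\to X$ is an affinoid perfectoid torsor under a profinite group $G$, then $\Vect(X_v)\simeq\Rep_G(S)$, and $v$-cohomology is continuous group cohomology.
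\end{convention}

\section{Recollection of decompletion and Lie algebra cohomology}\label{Sec-Recollection}

A map is \emph{standard \'etale} if it is a composite of rational embeddings and finite \'etale maps. Let $\mathbb T^e=\Sp F\langle T_1^{\pm1},\dots,T_e^{\pm1}\rangle$.

\begin{thm}\label{Thm-Decompletion}
Let $(t_1,\dots,t_e):U=\Sp R\to\mathbb T^e$ be standard \'etale. Put $\bar R_n=(R\otimes_FF_n)[t_1^{1/p^n},\dots,t_e^{1/p^n}]$, and let $\bar\Gamma$ be the Galois group of this tower over $R$. Then $\varinjlim_n\Rep_{\bar\Gamma}(\bar R_n)\to\Vect(U_v)$ is an equivalence. If $M\in\Rep_{\bar\Gamma}(\bar R_n)$ corresponds to $\cL$, then $\varinjlim_mH^i(\bar\Gamma,M\otimes_{\bar R_n}\bar R_m)=H^i(U_v,\cL)$.
\end{thm}
\begin{proof}
The limit of the tower is affinoid perfectoid. By Convention \ref{Conv-v}, it is enough that the tower be a decompletion system in the sense of \cite[Def.~A.1.2]{DLLZ}. In the arithmetic case this is \cite[Thm.~2.14]{MW}.

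In the geometric case we check the criterion \cite[Thm.~A.1.10]{DLLZ}, recalled in \cite[\S2.1]{MW}. The rings are stably uniform, and the tower over a rational subset of $\Sp\bar R_n$ has the same form. Give the perfectoid ring the norm with unit ball $\widehat\bigoplus_\alpha R^\circ t^\alpha$, where $\alpha\in(\bZ[\frac1p]\cap[0,1))^e$. The action is isometric and $\bar R_n$ is an orthogonal direct summand. On each $R^\circ t^\alpha$ in its complement, some basis element of $p^n\bar\Gamma$ acts by a nontrivial $p$-power root of unity. By the Koszul complex, $\zeta_p-1$ kills the cohomology of $p^n\bar\Gamma$ on the unit ball of the complement. This gives the required uniform strict exactness.
\end{proof}

The next theorem is due to Lazard \cite{Laz} in finite dimension. For Banach spaces see \cite[\S5]{RR}, and also \cite{Tam} for the second map.

\begin{thm}\label{Thm-Lazard}
Let $G$ be a compact $p$-adic Lie group with Lie algebra $\fg$. Let $V$ be a $\Qp$-Banach representation of $G$ all of whose vectors are locally analytic. Then the natural maps
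\[H^i(G,V)\leftarrow H^i_\la(G,V)\to H^i(\fg,V)^G\]
between continuous, locally analytic and Lie algebra cohomology are isomorphisms.
\end{thm}

\begin{lem}\label{Lem-Analytic}
Let such a group $G$ act continuously and $F$-linearly on an affinoid $F$-algebra $\cT$, and let $M\in\Rep_G(\cT)$. Then the action on $M$ is locally analytic for the operator norm, and $G$ acts smoothly on $H^i(\fg,M)$.
\end{lem}
\begin{proof}
Choose a surjection $F\langle x\rangle\to\cT$ from a Tate algebra. Let $\cT^+$ be the image of $\cO_F\langle x\rangle$, and let $M^+$ be the $\cT^+$-span of finitely many generators $\mu_i$ of $M$. On a small uniform open subgroup $H$ we have $(\gamma-1)x_j\in p^2\cT^+$ and $(\gamma-1)\mu_i\in p^2M^+$, hence $(\gamma-1)M^+\subset p^2M^+$. So $\gamma^s=\exp(s\log\gamma)$ on $M$, and the action is analytic in the coordinates $\gamma_1^{s_1}\cdots\gamma_k^{s_k}$ of $H$. For small $\eta\in\fg$, the element $\exp(\eta)$ acts on the Chevalley--Eilenberg complex by the exponential of the Lie derivative. The Lie derivative is null-homotopic, so $\exp(\eta)$ acts trivially on cohomology.
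\end{proof}

\section{Local description of Hodge--Tate crystals of level $n$}\label{Sec-Local}

\subsection{Preliminaries}
For a ring $B$, let $B^\tf$ be the $p$-adic completion of $B/B[p^\infty]$. It is the initial $p$-complete $p$-torsion free $B$-algebra. Likewise $B^\tf[\frac1p]$ is the initial $\Qp$-Banach algebra receiving a map from $B$ with bounded image.

\begin{dfn}
For a bounded prism $(A,I)$, put $\cB_n^+(A)=(A/\varphi^n(I)A)^\tf$ and $\cB_n(A)=\cB_n^+(A)[\frac1p]$. The maps $\cB_n\to\cB_m$ induced by $\varphi^{m-n}$ are the \emph{transition maps}. A \emph{crystal of level $n$} assigns to each $A\in(\fX)_\Prism$ a finite projective $\cB_n(A)$-module, compatibly with base change.
\end{dfn}

We have $I^{p^n}\subset(p,\varphi^n(I))$, so $I$ is topologically nilpotent in $\cB_n^+(A)$. If $I=(d)$, the image of $d$ in $W(A/d)$ is the Verschiebung of a unit. Thus for $k\geq 1$ the element $\varphi^k(d)$ is $p$ times a unit modulo $d$. It follows that
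\begin{equation}\label{Equ-Coprime}
p\in(\varphi^j(d),\varphi^n(d))\qquad\text{for }j\ne n.
\end{equation}

\begin{lem}\label{Lem-Descent}
Finite projective $\cB_n$-modules satisfy descent along covers of bounded prisms. A crystal of level $n$ is a sheaf, and has no higher cohomology on any prism.
\end{lem}
\begin{proof}
Let $A\to A'$ be $(p,I)$-completely flat. The derived $p$-completion of $\cB_n^+(A)\otimes^L_AA'$ is $p$-completely flat over $\cB_n^+(A)$. So it is a $p$-torsion free ring, and it equals $\cB_n^+(A')$ by the universal property. Hence $\cB^+_n$ sends the \v Cech nerve of a cover to the completed \v Cech nerve of a $p$-completely faithfully flat map. The first claim is now the descent theorem of Drinfeld--Mathew for vector bundles on generic fibers \cite[Thm.~2.2]{BS23}. The second follows from the exactness of these \v Cech complexes, which can be checked modulo $p$.
\end{proof}

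\begin{construction}
The affinoid perfectoids $\Spa(B,B^+)\to X$ lying over an affine open of $\fX$ form a basis of $X_v$. Each gives a perfect prism $\Ainf(B^+)\in(\fX)_\Prism$, and the transition maps identify $\cB_n(\Ainf(B^+))$ with $B$. We define $\Res(\bM)$ by evaluating $\bM$ on these prisms. By Lemma \ref{Lem-Descent} and Convention \ref{Conv-v}, the cohomology of $\bM$ and of $\Res(\bM)$ is the derived limit of their values. Restriction therefore gives the map \eqref{Equ-Comparison}. For $n=0$ this is the functor of \cite{MW}.
\end{construction}

\begin{lem}\label{Lem-PD}
Let $(A,(d))$ be a bounded prism and let $g_1,\dots,g_k$ be non-constant monic polynomials over $A$. Let
\[A'=A[z_1,\dots,z_k]\{y_1,\dots,y_k\}^\wedge,\qquad\delta(z_i)=0,\quad y_i=g_i(z_i)/d,\]
be the prismatic envelope, which is $(p,d)$-completely flat over $A$ by \cite[Prop.~3.13]{BS22}. Suppose that $c_i,b_i\in A$ satisfy $\delta(c_i)=0$ and $g_i(c_i)=db_i$. Then the quotient of $\cB_n(A')$ by the closed ideal generated by the $z_i-c_i$ is
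\[\cB_n(A)\{w_1,\dots,w_k\}_\pd,\qquad w_i=p^{-n}\varphi^n(y_i-b_i).\]
\end{lem}
\begin{proof}
Let $B$ be a $p$-complete $p$-torsion free $\cB_n^+(A)$-algebra. The prism $A'$ is the completion of the $\delta$-algebra with generators $z_i,y_i$ and relations $\delta(z_i)=0$, $dy_i=g_i(z_i)$. The functor $W$ is right adjoint to the forgetful functor from $\delta$-rings to rings. So $A$-algebra maps $A'\to B$ with $z_i\mapsto c_i$ correspond to tuples $v_i\in W(B)$ with $dv_i=0$, where $v_i$ is the image of $y_i-b_i$.

The $n$-th ghost component of $d$ is zero, and the others divide $p$ by \eqref{Equ-Coprime}. Hence $dv=0$ if and only if $v=V^n(v')$, where $v'$ has ghost components $(w,0,0,\dots)$ for some $w\in B$. The $n$-th ghost component of $v$ is then $p^nw$. Such a $v'$ exists exactly when $w$ has all divided powers in $B$ (\cite[Lem.~3.2.6]{Dri}, \cite[Variant~3.4.12]{BL}). Therefore $(A'/(\varphi^n(d),z-c))^\tf$ is the completed divided power polynomial ring over $\cB_n^+(A)$ on the $w_i$. Now invert $p$.
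\end{proof}

\subsection{Framed prisms}
\begin{notation}\label{Notation-Embedded}
We call $\fX=\Spf R^+$ \emph{embedded} if it comes with a presentation
\[R^+=P/J,\qquad P=\cO_F\langle T_1^{\pm1},\dots,T_r^{\pm1}\rangle,\qquad J=(f_1,\dots,f_l).\]
We assume this for the rest of \S\ref{Sec-Local}. Put $R=R^+[\frac1p]$ and $\partial_j=T_j\partial/\partial T_j$, and let $t_j\in R$ be the image of $T_j$.

Let $\Lambda_0=W(\kappa)[[q-1]]$ in the arithmetic case. In the geometric case let $\Lambda_0=\Ainf(\cO_K)$ and $q=[\epsilon^{1/p}]$. Put $\Phi(z)=(z^p-1)/(z-1)$ and $d=\Phi(q)$. Then $\Lambda=\Lambda_0\langle T_1^{\pm1},\dots,T_r^{\pm1}\rangle$, with $\delta(q)=\delta(T_j)=0$ and the ideal $(d)$, is an object of $(P)_\Prism$. We regard the $f_i$ as elements of $\Lambda$, using $P\subset\Lambda$ in the arithmetic case and choosing lifts in the geometric case.

Let $\Gamma=\Zp^r\rtimes\Zp^\times$. The element with coordinates $(s_0,s_1,\dots,s_r)$ acts on $\Lambda$ by $q\mapsto q^{s_0}$ and $T_j\mapsto q^{ps_j}T_j$. In the geometric case we take $\Gamma=\Zp^r$ and $s_0=1$, and omit below every variable attached to the coordinate $s_0$.

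We have $\cB_n(\Lambda)=F_n\langle T^{\pm1/p^n}\rangle$, where $\zeta_{p^{n+1}}$ and $T_j^{1/p^n}$ are the classes of $q$ and $T_j$, and the transition maps are the inclusions. Put $R_n=R\otimes_{P[1/p]}\cB_n(\Lambda)$. These rings form a tower of finite \'etale Galois covers of $R$ with group $\Gamma$. Its limit is Zariski closed in the perfectoid torus, so it is an affinoid perfectoid $\Gamma$-torsor $\Spa(S,S^+)\to X$ \cite[Lem.~II.2.2]{Sch}. The maps $R_n\to S$ preserve spectral seminorms.
\end{notation}

A \emph{framing} of $A\in(\fX)_\Prism$ is a morphism $\Lambda\to A$ in $(P)_\Prism$. So a framed prism is a bounded prism over $\Lambda$ in which $f_i=dy_i$ for some (unique) elements $y_i$. For example, $\Ainf(S^+)$ is framed by the Teichm\"uller lifts of its compatible systems of roots. We call $A$ \emph{$N$-bounded} if $p^N$ kills $(A/I)[p^\infty]$. For a general model there is no evident initial framed prism, so we fix the bound first.

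\begin{lem}\label{Lem-Envelope}
For each $N\geq0$ there is an initial $N$-bounded framed prism $D_N$. The image of $R_n$ and the elements $\varphi^n(y_i)$ generate a dense subring of $\cB_n(D_N)$.
\end{lem}
\begin{proof}
Consider the $\delta$-$\Lambda$-algebras $B$, not necessarily complete, such that
\[d\text{ is a non-zero-divisor},\qquad f_i\in dB,\qquad p^{N+1}x\in dB\Rightarrow p^Nx\in dB.\]
They are closed under limits and filtered colimits. So they form a reflective subcategory \cite[Thm.~2.48]{AR}, which has an initial object $B$.

Let $B'\subset B$ be the preimage of the $\Lambda[\frac1p]$-subalgebra of $B[\frac1p]$ generated by all $\varphi^j(y_i)$. It is a $\delta$-subring. Suppose $p^{N+1}x=dy$ with $x,y\in B'$. Then $p^Nx=dw$ with $w\in B$, and $pw=y$, so $w\in B'$. Thus $B'$ satisfies the three conditions, and $B'=B$ because $B$ is initial.

Let $D_N$ be the derived $(p,d)$-completion of $B$. Its derived reduction modulo $d$ is the classical $p$-completion of $B/d$, whose $p$-power torsion is killed by $p^N$. Hence $D_N$ is discrete, $d$-torsion free and classically complete, and it is the required prism. The image of $B[\frac1p]$ is dense in $\cB_n(D_N)$. For $j\ne n$, the element $\varphi^j(y_i)=\varphi^j(f_i)/\varphi^j(d)$ comes from $\cB_n(\Lambda)$ by \eqref{Equ-Coprime}. This proves the second claim.
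\end{proof}

By the universal property there are maps $D_{N+1}\to D_N$, and $\Gamma$ acts on each $D_N$. Let $D_N^k$ be the universal prism over $D_N$ with $k$ further framings. Explicitly,
\[D_N^1=D_N[z_0,\dots,z_r]\Big\{\frac{\Phi(z_0)}d,\frac{z_1-1}d,\dots,\frac{z_r-1}d\Big\}^\wedge,\]
with second framing $q\mapsto z_0$, $T_j\mapsto z_jT_j$. The prism $D_N^k$ uses $k$ such sets of variables. It is completely flat over $D_N$, hence $N$-bounded \cite[Cor.~4.8]{BMS}. So it is the initial $N$-bounded prism with $k+1$ framings, and $D_N^\bullet$ is cosimplicial.

\begin{lem}\label{Lem-Cech}
We have $\Vect((\fX)_\Prism,\cB_n)\simeq\varprojlim_N\Strat(\cB_n(D_N^\bullet))$ and $R\Gamma((\fX)_\Prism,\bM)=R\varprojlim_N\bM(D_N^\bullet)$.
\end{lem}
\begin{proof}
Let $h$ be the sheaf of framings. The perfection of $\Lambda$ corresponds to a perfectoid quasi-syntomic cover of $P$. So every prism has a cover admitting a framing, by \cite[Prop.~7.11]{BS22} as in \cite[Lem.~4.9]{MW}. Thus $h$ covers the final object. Every prism in the site is $N$-bounded for large $N$, so $h^{k+1}$ is the colimit of the sheaves represented by the $D_N^k$. Now apply Lemma \ref{Lem-Descent}.
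\end{proof}

We next describe $\cB_n(D_N^k)$ by functions on $\Gamma^k$. The \emph{$n$-box} with centre $\tau\in\Gamma$ is defined by $s_0\equiv\tau_0\bmod p^{n+1}$ and $s_j\equiv\tau_j\bmod p^n$ for $j\geq1$. On it we use the coordinates
\[w_0=p^{-n}(s_0-\tau_0),\qquad w_j=p^{-n}(\zeta_p-1)(s_j-\tau_j).\]
For an $F_0$-Banach algebra $B$, let $C_n(\Gamma^k,B)$ be the ring of functions given on each product of $n$-boxes by an element of $B\{w\}_\pd$.

Since $p$ and $\zeta_p-1$ have divided powers, the choice of centres is irrelevant and $C_n\subset C_{n+1}$. For the same reason each such series is an analytic function on the box, so it is determined by its values. Conversely, a function that is analytic on all balls of radius $|p|^n$ lies in $C_{n+1}$. Hence
\begin{equation}\label{Equ-la}
\bigcup_nC_n(\Gamma^k,B)=C^\la(\Gamma^k,B).
\end{equation}

\begin{lem}\label{Lem-Functions}
Let $\iota$ be the framing of $D_N$. Evaluation at the framings $\iota\gamma_1,\dots,\iota\gamma_k$ gives isomorphisms $\cB_n(D_N^k)\cong C_n(\Gamma^k,\cB_n(D_N))$. They are compatible with $n$, with $N$, and with the cosimplicial structure on cochains.
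\end{lem}
\begin{proof}
The compatibilities follow from the universal properties. We write the proof for $k=1$; the general case only has more variables. In $\cB_n(D_N^1)$ we have $\Phi(z_0^{p^n})=0$ and $z_j^{p^n}=1$. These equations have simple roots, namely the classes in $F_n$ of $q^{\tau_0}$ and $q^{p\tau_j}$. So $\cB_n(D_N^1)$ is a product indexed by the $n$-boxes. Lemma \ref{Lem-PD}, with $c=(q^{\tau_0},q^{p\tau_1},\dots,q^{p\tau_r})$, computes each factor.

At the element with coordinates $s$, the functions $\varphi^n(\Phi(z_0)/d)$ and $\varphi^n((z_j-1)/d)$ take the values
\begin{equation}\label{Equ-u}
u_\gamma:=s_0\frac{\zeta_p-1}{\zeta_p^{s_0}-1}\qquad\text{and}\qquad(\zeta_p-1)s_j.
\end{equation}
As $\zeta_p^{s_0}$ is constant on a box, the variables of Lemma \ref{Lem-PD} agree with the $w_j$ up to units of $\cO_{F_0}$.
\end{proof}

\subsection{Crystals as representations over tubes}
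Let $\mathfrak a=(d,f_1,\dots,f_l)\subset\Lambda$ and $\mathcal M=(\mathfrak a/\mathfrak a^2)[\frac1p]$. Put
\[\cN=\Sym_{R_0}(\mathcal M)/(d-1),\qquad\cN_n=\cN\otimes_{R_0}R_n,\]
where $d$ is viewed in $\mathcal M$. The algebra $\cN$ is generated over $R_0$ by the classes $Y_i$ of the $f_i$. For a framed prism $A$, division by $d$ gives a map $\cN\to\cB_0(A)$, and hence
\begin{equation}\label{Equ-N}
\cN_n\to\cB_n(A),\qquad Y_i\mapsto\varphi^n(y_i).
\end{equation}
For $A=\Ainf(S^+)$ we denote this map by $\sigma:\cN_n\to S$. For $A=D_N$ it has dense image by Lemma \ref{Lem-Envelope}.

The semi-linear action $x\mapsto u_\gamma^{-1}\gamma(x)$ of $\Gamma$ on $\mathcal M$ fixes $d$. It induces an action on $\cN_n$ for which these two maps are equivariant. Taylor's formula gives
\begin{equation}\label{Equ-Action}
\gamma(Y_i)=u_\gamma^{-1}\Big(Y_i+(\zeta_p-1)\sum_{j=1}^rs_j\,\partial_jf_i\Big).
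\end{equation}

\begin{lem}\label{Lem-Ghost}
There are elements $a_{i,n}\in R_n$ such that, for every framed prism $A$, the map \eqref{Equ-N} sends $Y_i-a_{i,n}$ into $p^n\cB_n^+(A)$.
\end{lem}
\begin{proof}
For $y\in A$, let $y^{(j)}\in A$ be the Witt components of its image under $A\to W(A)$. Then
\[\varphi^n(y)=\sum_{j<n}p^j(y^{(j)})^{p^{n-j}}+p^ny^{(n)}.\]
In $A[\frac1p]$ the sum over $j<n$ equals $Q_n(y,\varphi(y),\dots,\varphi^{n-1}(y))$, for a universal polynomial $Q_n$ with rational coefficients. By \eqref{Equ-Coprime}, the fractions $\varphi^j(f_i)/\varphi^j(d)$ with $j<n$ are defined in $\cB_n(\Lambda)$. Let $a_{i,n}$ be the image in $R_n$ of the value of $Q_n$ at these fractions.
\end{proof}

For the rest of this section we assume that $X$ is smooth.

\begin{construction}\label{Cons-Tube}
The conormal module $\cC=\mathcal M/R_0d=(J/J^2)\otimes_{R^+}R_0$ is projective. The map $R_0\to\mathcal M$, $1\mapsto d$, is injective, because its composite with $\sigma$ is. So $\Spec\cN$ is a torsor under the normal bundle, and in particular it is smooth. Let $\cT_n$ be the ring of functions on the affinoid domain
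\[\{\,|Y_i-a_{i,n}|\le|p|^n\text{ for all }i\,\}\]
in the analytification of $\Spec\cN_n$ over $\Sp R_n$. This ring is reduced, so its spectral norm defines its topology \cite[6.2.4]{BGR}. The image of $\cN_n$ in it is dense. By Lemma \ref{Lem-Ghost}, the map \eqref{Equ-N} extends uniquely to a continuous map $\cT_n\to\cB_n(A)$.

Taking $A=\Ainf(S^+)$ gives $\|\sigma(Y_i)-a_{i,n}\|\le|p|^n$. Thus $\|a_{i,n+1}-a_{i,n}\|\le|p|^n$, and we obtain transition maps $\cT_n\to\cT_{n+1}$. By \eqref{Equ-Action} we have $\gamma(Y_i-a_{i,n})=u_\gamma^{-1}(Y_i-a_{i,n})+b$ with $b\in R_n$, and applying $\sigma$ shows that $\|b\|\le|p|^n$. So $\Gamma$ acts on $\cT_n$. The action is isometric and has continuous orbits on $\cN_n$, hence it is continuous.
\end{construction}

\begin{prop}\label{Prop-Sandwich}
There is an integer $c\geq0$ such that for every $n$ there is a continuous $\cN_n$-algebra map $\cB_n(D_0)\to\cT_{n+c}$. It is $\Gamma$-equivariant, and for every $N$ the composites
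\[\cB_n(D_N)\to\cB_n(D_0)\to\cT_{n+c}\to\cB_{n+c}(D_N),\qquad\cT_n\to\cB_n(D_0)\to\cT_{n+c}\]
are the transition maps.
\end{prop}
\begin{proof}
Since $X$ is smooth, the map $\cC\to R_0^r$, $f\mapsto(\partial_jf)_j$, has a left inverse. Say it sends the $j$-th basis vector to $\sum_i\rho_{ji}f_i$. Choose $c$ with $\|p^{c-1}\rho_{ji}\|\le1$ for all $i,j$.

We claim that for every classical point $v:\cT_{n+c}\to C$, the restriction of $v$ to $\cN_n$ factors through a continuous homomorphism $\cB_n(D_0)\to C$. Extend $v|_{R_{n+c}}$ to $x:S\to C$. The points $v$ and $x\sigma$ of $\Spec\cN$ differ by a linear form $\lambda:\cC\to C$, and
\[|\lambda(f_i)|=|v(Y_i)-x\sigma(Y_i)|\le|p|^{n+c}.\]
Put $\omega_j=\sum_ix(\rho_{ji})\lambda(f_i)$. Then $\omega_j\in p^{n+1}\cO_C$ and
\begin{equation}\label{Equ-Move}
v(Y_i)=x\sigma(Y_i)+\sum_jx(\partial_jf_i)\,\omega_j.
\end{equation}

The prism $A=\Ainf(\cO_C)$ is framed through $x$. Let
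\[A'=A[z_1,\dots,z_r]\{(z_j-1)/d\}^\wedge,\]
with the \emph{new} framing $q\mapsto q$, $T_j\mapsto z_jT_j$. It is completely flat over $A$, hence $0$-bounded, so it receives a map from $D_0$. Modulo $d$, this map sends $y_i$ to
\[x\sigma(Y_i)+\sum_jx(\partial_jf_i)(z_j-1)/d.\]
The elements $p^{-n}\omega_j$ have divided powers in $\cO_C$. So Lemma \ref{Lem-PD} provides a continuous $C$-algebra map $\cB_n(A')\to C$ with $z_j\mapsto1$ and $\varphi^n((z_j-1)/d)\mapsto\omega_j$. The composite $\cN_n\to\cB_n(D_0)\to\cB_n(A')\to C$ agrees with $v$ on $R_n$, and also on the $Y_i$ by \eqref{Equ-Move}. This proves the claim.

A continuous homomorphism to $C$ sends the bounded ring $\cB_n^+(D_0)$ into $\cO_C$. So if $h\in\cN_n$ maps into $p^k\cB_n^+(D_0)$, the claim shows that its spectral norm in $\cT_{n+c}$ is at most $|p|^k$. Hence $\cN_n\to\cT_{n+c}$ factors through a bounded map on the dense image of $\cN_n$ in $\cB_n(D_0)$, and it extends by continuity. The other assertions hold on $\cN_n$, and therefore everywhere by density.
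\end{proof}

\begin{thm}\label{Thm-Local}
Let $\fX$ be embedded, with smooth generic fiber. Evaluation at $D_0$, followed by base change to the rings $\cT_m$, is an equivalence
\[\varinjlim_n\Vect((\fX)_\Prism,\cB_n)\simeq\varinjlim_n\Rep_\Gamma(\cT_n).\]
If $\bM$ corresponds to $M$, then $\varinjlim_mH^i((\fX)_\Prism,\bM_m)=\varinjlim_mH^i(\Gamma,M\otimes\cT_m)$. Under these identifications, $\Res$ and \eqref{Equ-Comparison} are induced by the maps $\cT_m\to S$.
\end{thm}
\begin{proof}
Lemma \ref{Lem-Functions} and Proposition \ref{Prop-Sandwich} factor the transition maps as cosimplicial maps
\[\cB_n(D_N^\bullet)\to\cB_n(D_0^\bullet)\to\cB_{n+c}(D_N^\bullet),\]
compatibly in $N$. So the projection $\varprojlim_N\Strat(\cB_n(D_N^\bullet))\to\Strat(\cB_n(D_0^\bullet))$ has an inverse up to raising the level by $c$. The same holds for $R\varprojlim_N\bM(D_N^\bullet)\to\bM(D_0^\bullet)$. By Lemma \ref{Lem-Cech}, the colimits over $n$ of the categories of crystals and of their cohomology are therefore computed by the cosimplicial ring
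\[\varinjlim_n\cB_n(D_0^\bullet)=\varinjlim_nC_n(\Gamma^\bullet,\cB_n(D_0))=\varinjlim_nC^\la(\Gamma^\bullet,\cT_n).\]
The last equality uses \eqref{Equ-la} and Proposition \ref{Prop-Sandwich}. By Lemma \ref{Lem-Analytic} we have $\Strat(C^\la(\Gamma^\bullet,\cT_n))=\Rep_\Gamma(\cT_n)$, and Theorem \ref{Thm-Lazard} identifies the cohomology.

Finally, the \v Cech nerve of $\Spa(S,S^+)\to X$ gives a cosimplicial perfect prism under $D_0^\bullet$. The resulting map from $\cB_n(D_0^\bullet)$ to continuous $S$-valued cochains is induced by $\cB_n(D_0)\to S$. By density this map factors through $\cT_{n+c}$, which gives the last assertion.
\end{proof}

\section{Crystals of higher level as generalised representations}\label{Sec-Global}

The aim of this section is the following theorem, together with its converse.

\begin{thm}\label{Thm-Global}
Let $\fX$ be as in Theorem \ref{Main}, with $X$ smooth. Then the tensor functor $\Res:\varinjlim_n\Vect((\fX)_\Prism,\cB_n)\to\Vect(X_v)$ is an equivalence, and the maps \eqref{Equ-Comparison} are isomorphisms.
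\end{thm}

\subsection{A local version of Theorem \ref{Thm-Global}}

\begin{prop}\label{Prop-Tube}
Let $\fX$ be embedded, with smooth generic fiber. Then base change $\varinjlim_n\Rep_\Gamma(\cT_n)\to\Rep_\Gamma(S)$ is an equivalence, and $\varinjlim_mH^i(\Gamma,M\otimes\cT_m)=H^i(\Gamma,M\otimes S)$ for every $M$.
\end{prop}
\begin{proof}
\emph{Step 1: localisation.} Pull back $R_n$, $\cN_n$, $\cT_n$ and $S$ to the members of a finite rational cover of $X$. Finite projective modules glue along the resulting covers, and their alternating \v Cech complexes are exact. These are complexes of Banach spaces, so they are strictly exact. Hence continuous actions glue, and the \v Cech complexes stay exact on continuous cochains. Since filtered colimits commute with finite limits, we may work locally on $X$.

The forms $d\log t_j$ generate $\Omega^1_X$. So near any point some of the $t_j$ define an \'etale map to a torus, which is standard \'etale after shrinking \cite[Lem.~2.2.8]{Hub}. We replace $R$ by such a rational localisation and keep the notation. After renumbering, $(t_1,\dots,t_e):\Sp R\to\mathbb T^e$ is standard \'etale.

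Let $\Gamma'\cong\Zp^{r-e}$ be the normal subgroup given by $s_0=1$ and $s_1=\dots=s_e=0$. Then $\bar\Gamma=\Gamma/\Gamma'$ and $\bar R_n=R_n^{\Gamma'}$ are as in Theorem \ref{Thm-Decompletion}. By that theorem and Convention \ref{Conv-v}, it suffices to prove that
\begin{equation}\label{Equ-Inflation}
\varinjlim_n\Rep_{\bar\Gamma}(\bar R_n)\to\varinjlim_n\Rep_\Gamma(\cT_n)
\end{equation}
is an equivalence which preserves the colimits of the cohomology groups.

\emph{Step 2: tubes and polydiscs.} The map $(J/J^2)\otimes R\to R^{r-e}$, $f\mapsto(\partial_jf)_{j>e}$, is now bijective. So there are $R$-linear combinations $x_{e+1},\dots,x_r$ of the $Y_i$ and a constant $\nu\in F_0^\times$ with
\[\cN=R_0[x_{e+1},\dots,x_r],\qquad\gamma(x_j)=u_\gamma^{-1}(x_j+\nu s_j).\]
After scaling, we may assume that the coefficients of these combinations are power-bounded. Let $b_{j,n}\in R_n$ be the same combinations of the $a_{i,n}$. Then $\|\sigma(x_j)-b_{j,n}\|\le|p|^n$. As in Construction \ref{Cons-Tube}, the rings
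\[\cP_n=R_n\langle p^{-n}(x_j-b_{j,n})\mid j>e\rangle\]
form a direct system with continuous $\Gamma$-action, and there are maps $\cP_n\to\cT_n$.

Conversely, write $Y_i=L_i(x)$ with $L_i$ affine-linear over $R_0$. The element $Y_i-L_i(b_m)$ of $\cP_m$ and the element $\sigma(Y_i)-L_i(b_m)$ of $S$ both have norm $O(|p|^m)$. For $m\gg n$ it follows that $\|L_i(b_m)-a_{i,n}\|\le|p|^n$, and then that $\|Y_i-a_{i,n}\|\le|p|^n$ in $\cP_m$. So there are maps $\cT_n\to\cP_m$. All these maps extend the natural maps between the $\cN_n$. Hence we may replace $\cT_n$ by $\cP_n$ in \eqref{Equ-Inflation}.

\emph{Step 3: essential surjectivity.} Let $M\in\Rep_\Gamma(\cP_n)$ and put $M_m=M\otimes_{\cP_n}\cP_m$. The standard basis of $\fg'=\operatorname{Lie}\Gamma'$ acts on $\cP_n$ by the derivations $\nu\,\partial/\partial x_j$. Dividing its action on $M$ by $\nu$ gives an integrable $R_n$-linear connection $(\nabla_j)_{j>e}$. By Lemma \ref{Lem-Analytic}, there is $k$ such that every $p^k\nabla_j$ has operator norm at most $1$. For $m\geq\max(n,k+2)$ and $\mu\in M$, the series
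\[\sum_\alpha\nabla^\alpha(\mu)\otimes\frac{(b_m-x)^\alpha}{\alpha!}\]
converges in $M_m$. Its sum is horizontal and is congruent to $\mu$ modulo $(x-b_m)$. So the $R_m$-linear map $M_m^\nabla\to M_m/(x-b_m)M_m$ is surjective. It is also injective, since a horizontal section vanishing along $x=b_m$ vanishes there to all orders. In particular $M_m^\nabla$ is finite projective over $R_m$.

Consider the horizontal map $M_m^\nabla\otimes_{R_m}\cP_m\to M_m$. On each fiber of $\Sp\cP_m\to\Sp R_m$, its cokernel is a coherent sheaf with connection on a polydisc, hence locally free. The cokernel vanishes at the centre, so it is zero. The ranks agree, and therefore the map is an isomorphism.

The module $M_m^\nabla$ is $\Gamma$-stable because $\Gamma'$ is normal. An open subgroup of $\Gamma'$ acts trivially on it. After increasing $m$, we may assume that $p^m\Gamma'$ acts trivially. Galois descent along $\bar R_m\to R_m$ now shows that $M_m$ comes from $\Rep_{\bar\Gamma}(\bar R_m)$.

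\emph{Step 4: cohomology.} Let $M\in\Rep_{\bar\Gamma}(\bar R_n)$. We use the subscript $\infty$ for uncompleted colimits, and write $\fg,\bar\fg$ for the Lie algebras of $\Gamma,\bar\Gamma$. A closed relative form of positive degree on a polydisc becomes exact on a polydisc of strictly smaller radius. So $H^j(\fg',\cP_\infty)$ is $R_\infty$ for $j=0$ and vanishes for $j>0$. Invariants of smooth representations of a compact group over $\Qp$ are exact and commute with filtered colimits. By Theorem \ref{Thm-Lazard}, Lemma \ref{Lem-Analytic} and the Hochschild--Serre spectral sequence for $\fg'\subset\fg$, we get
\begin{align*}
\varinjlim_mH^i(\Gamma,M\otimes\cP_m)&=H^i(\fg,M\otimes\cP_\infty)^\Gamma=H^i(\bar\fg,M\otimes R_\infty)^\Gamma\\
&=H^i(\bar\fg,M\otimes\bar R_\infty)^{\bar\Gamma}=\varinjlim_mH^i(\bar\Gamma,M\otimes\bar R_m).
\end{align*}
By naturality, this identification is the inflation map. Taking $i=0$ and applying it to internal Homs shows that \eqref{Equ-Inflation} is fully faithful.
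\end{proof}

\subsection{Proof of Theorem \ref{Thm-Global}}
For embedded $\fX$, combine Theorem \ref{Thm-Local}, Proposition \ref{Prop-Tube} and Convention \ref{Conv-v}.

In general, take finitely many topological generators $g_i$ over $\cO_F$ of the ring of an affine open. Near a given point, one of $g_i$ and $1+g_i$ is a unit. So $\fX$ has a finite cover by embedded affine opens. Since $\fX$ is separated, their intersections are closed in their products, and hence are embedded too. Crystals, generalised representations and their cohomology satisfy descent for this cover. The descent involves only finite limits, so it commutes with the colimit over the level. \qed

\subsection{Singular generic fibers}

\begin{thm}\label{Thm-Singular}
Let $\fX$ be embedded, and assume that $X$ is not smooth. Then there is a crystal $\bM$ of rank one for which \eqref{Equ-Comparison} is not injective in some degree.
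\end{thm}
\begin{proof}
Let $X'$ be a non-smooth connected component of $X$, with idempotent $1_{X'}\in R$, and put $h=\dim X'$. An irreducible component of $X'$ of dimension $h$ contains a non-smooth point $x$ of $X$, since otherwise it would be a smooth connected component. The embedding dimension $e$ at $x$ satisfies $e>h$. Renumber so that $d\log t_1,\dots,d\log t_e$ form a basis of the cotangent space at $x$. Define $\bar\Gamma$ and $\bar\fg$ as above, and put $k=\dim\bar\Gamma$.

We first show that $H^k(X'_v,\cL)=0$ for every $\cL$. Noether normalisation gives a finite map from $X'$ to the polydisc $\{|T_j-1|\le|p|\}\subset\mathbb T^h$. The pull-back of the perfectoid toric tower is affinoid perfectoid as a $v$-sheaf, because finite algebras over perfectoid rings have perfectoidizations \cite[Thm.~10.11]{BS22}. It is a torsor under a compact $p$-adic Lie group of dimension $k-e+h<k$. The vanishing follows from Convention \ref{Conv-v}.

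Let $V=\bigwedge^k\bar\fg$, which is the character $s_0^e$ of $\Gamma$. By Poincar\'e duality for Lie algebras, $H^k(\bar\fg,V)=\Qp$, with trivial action. Let $\omega$ be a locally analytic cocycle on $\bar\Gamma$ representing a generator (Theorem \ref{Thm-Lazard}), inflated to $\Gamma$. By \eqref{Equ-la} and Lemmas \ref{Lem-Cech} and \ref{Lem-Functions}, for large $n$ the character $V$ defines a crystal $\bM$ of level $n$, and $\omega$ defines a class in $H^k((\fX)_\Prism,\bM)$. The map \eqref{Equ-Comparison} is $R$-linear, so it kills $1_{X'}\omega$. It remains to show that this class is nonzero at every level $m\geq n$.

Lift $x$ to a map $S\to C$, and let $\mathrm{ev}:\cB_m(D_0)\to C$ be the induced point. By Lemma \ref{Lem-Functions}, the action of $\Gamma$ on $\cB_m(D_0)$ is locally analytic, and $\fg$ acts by continuous $R_m$-linear derivations. Let $\fh\subset\fg\otimes_{\Qp}C$ be the stabiliser of $\mathrm{ev}$, that is, the subalgebra of those $\eta$ for which the point derivation $\mathrm{ev}\circ\eta$ vanishes. By density it is enough to test this on the $Y_i$. By \eqref{Equ-Action}, $\fh$ is therefore defined by
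\[\eta_0\,\mathrm{ev}(Y_i)=(\zeta_p-1)\sum_{j\geq1}\eta_j\,\partial_jf_i(x)\qquad(1\le i\le l).\]
The solutions with $\eta_0=0$ form the tangent space of $X$ at $x$.

In the arithmetic case there is also a solution with $\eta_0\ne0$. Indeed, the framing and the inclusion $\overline K\subset\mathbf B_{\rm dR}^+$ give two continuous maps $P\to\mathbf B_{\rm dR}^+/d^2$ lifting $x$. They differ by a derivation, and the second kills $J$. Hence $(\mathrm{ev}(Y_i))_i$ lies in the image of the Jacobian matrix $(\partial_jf_i(x))$.

So in both cases $\fh\to\bar\fg\otimes C$ is an isomorphism. The composite
\[H^k((\fX)_\Prism,\bM_m)\to H^k_\la(\Gamma,V\otimes\cB_m(D_0))\to H^k(\fg,V\otimes\cB_m(D_0))\xrightarrow{\mathrm{ev}}H^k(\fh,V\otimes C)\]
therefore sends $1_{X'}\omega$ to a generator of $H^k(\bar\fg,V)\otimes C$.
\end{proof}

\begin{rmk}
Full faithfulness can fail as well. Let $R^+=\cO_F[T_1]/(T_1-1)^2$. The cocycle $s_1$ defines an extension of the trivial crystal by the crystal attached to $s_0$. Restricting to the tangent line as above shows that this extension splits at no level. Its image under $\Res$ splits. In the arithmetic case this is because $H^1(G_F,C(1))=0$, and in the geometric case because $F$ is perfectoid.
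\end{rmk}

\section{The Sen operator and the level}\label{Sec-Sen}

In this section we are in the arithmetic case, $\fX$ is smooth over $\cO_K$, and $a=E'(\pi)$. The fiber of a generalised representation at a classical point is a semi-linear $C$-representation of an open subgroup of $G_K$. Its Sen weights are normalised so that $C(1)$ has weight $1$.

\begin{thm}\label{Thm-Level}
The functor $\Res:\Vect((\fX)_\Prism,\cB_n)\to\Vect(X_v)$ is fully faithful and preserves cohomology. An object lies in its essential image if and only if its Sen weights at all classical points belong to $\bZ+(p^na)^{-1}\mathfrak m_C$.
\end{thm}

The assertion is Zariski local. So we assume that $\fX=\Spf R^+$ is \'etale over $\cO_K\langle T_1^{\pm1},\dots,T_e^{\pm1}\rangle$, and put $R=R^+[\frac1p]$. By Theorem \ref{Thm-Global}, it is enough to compare level $n$ with each level $m\geq n$. We fix such an $m$.

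\subsection{Reduction to a divided power group}
Let $\fS=W(\kappa)[[u]]$. Let $(A,(E(u)))$ be the Breuil--Kisin prism lifting $R^+$, which is completely \'etale over $\fS\langle T^{\pm1}\rangle$ and has $\delta(u)=\delta(T_j)=0$. It covers the final object \cite[Lem.~4.9]{MW}. Its \v Cech nerve $A^\bullet$ has $A^1=A\widehat\otimes_\fS\mathfrak G$, where
\[\mathfrak G=\fS[u_1,z_1,\dots,z_e]\{\xi_0,\dots,\xi_e\}^\wedge,\qquad\xi_0=\frac{u-u_1}{E(u)},\quad\xi_j=\frac{1-z_j}{E(u)}.\]
The second map $A\to A^1$ sends $u$ to $u_1$ and $T_j$ to $z_jT_j$ (cf.\ \cite[Lem.~4.11]{MW}).

Put $B_n^\bullet=\cB_n(A^\bullet)$. By Lemma \ref{Lem-Descent}, crystals of level $n$ and their cohomology are given by $\Strat(B_n^\bullet)$. For a Banach $R$-algebra $Q$, the continuous $R$-algebra maps $B_n^\bullet\to Q$ form the nerve of a groupoid $\cG_n(Q)$. Its objects are the points of the finite \'etale $R$-algebra
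\[B_n^0=R[\pi^{1/p^n},T_1^{1/p^n},\dots,T_e^{1/p^n}].\]

\begin{lem}\label{Lem-Transitive}
Let $K_m=K(\pi^{1/p^m})$. There is a finite extension $L/K_m$ such that $R'=B_m^0\otimes_{K_m}L$ has the following property. For every $n\le m$, the scheme of objects of $\cG_n$ becomes a constant finite set over $R'$, and any two of its elements are isomorphic in $\cG_n(R')$.
\end{lem}
\begin{proof}
It suffices to treat $n=m$. We take $\zeta_{p^m}\in L$. The objects are then obtained from the tautological object $o$ by multiplying the roots by powers $\zeta_{p^m}^{s_j}$. To join such an object to $o$, it is enough to find a continuous $K_m$-algebra map $\cB_m(\mathfrak G)\to L$ with $u_1\mapsto\zeta_{p^m}^{s_0}\pi^{1/p^m}$ and $z_j\mapsto\zeta_{p^m}^{s_j}$.

Base change along $\fS\to\Ainf(\cO_C)$, $u\mapsto[\pi^\flat]$, and apply Lemma \ref{Lem-PD} with
\[c=([\epsilon]^{s_0}[\pi^\flat],[\epsilon]^{s_1},\dots,[\epsilon]^{s_e}).\]
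This gives such maps with values in $C$, and the image of $(\varphi^m(\xi_j))_j$ can be any point of a certain ball in $C^{e+1}$. Choose a point with algebraic coordinates. By \eqref{Equ-Coprime}, the elements $u_1$, $z_j$ and $\varphi^m(\xi_j)$ generate a dense $K_m$-subalgebra of $\cB_m(\mathfrak G)$. So the map takes values in a finite extension of $K_m$. Let $L$ contain these finitely many extensions.
\end{proof}

Let $Q$ be a finite \'etale $R'$-algebra, and let $G_n$ be the automorphism group of $o$ in $\cG_n$ over $Q$. Let $\cA_n^\bullet$ be the cosimplicial ring of its nerve. Choose arrows $g_\tau:o\to\tau$ for all objects $\tau$, with $g_o=1$. The rule $(g:\tau\to\tau')\mapsto g_{\tau'}^{-1}gg_\tau$ defines a quasi-inverse to the inclusion $G_n\subset\cG_n$, naturally on Banach $Q$-algebras. Hence restriction is an equivalence
\begin{equation}\label{Equ-Vertex}
\Strat(B_n^\bullet\otimes_RQ)\simeq\Strat(\cA_n^\bullet),
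\end{equation}
and it induces homotopy equivalences of the complexes computing cohomology. These restrictions commute with the transition maps.

We write $\xi_j$ also for its image under the transition maps. Lemma \ref{Lem-PD}, with $c=(u,1,\dots,1)$, gives
\[\cA_n^1=Q\{p^{-n}\xi_0,\dots,p^{-n}\xi_e\}_\pd\subset Q[[\xi]],\]
and similarly for $\cA_n^k$. The transition maps are the inclusions. By \cite[Prop.~4.13]{MW}, the group law of $G_0$ is
\[\xi\cdot\xi'=\xi+(1-a\xi_0)\xi'.\]
The same formula then holds for every $G_n$.

\begin{lem}\label{Lem-Group}
Let $(H,\varepsilon)\in\Strat(\cA_m^\bullet)$. There are unique commuting nilpotent endomorphisms $\theta_1,\dots,\theta_e$ and a unique endomorphism $\phi$ of $H$, with $[\phi,\theta_j]=-a\theta_j$, such that
\begin{equation}\label{Equ-epsilon}
\varepsilon=\exp\Big(\sum_{j\geq1}\theta_j\xi_j\Big)\sum_{k\geq0}\prod_{i=0}^{k-1}(\phi+ia)\frac{\xi_0^k}{k!}.
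\end{equation}
The functor $\Strat(\cA_n^\bullet)\to\Strat(\cA_m^\bullet)$ is fully faithful and preserves cohomology. Its essential image contains $(H,\varepsilon)$ if and only if, at every classical point of $\Sp Q$, the eigenvalues of $-\phi/a$ lie in $\bZ+(p^na)^{-1}\mathfrak m_C$.
\end{lem}
\begin{proof}
The cocycle condition is an identity of formal power series. It is solved in \cite[Lem.~4.20 and 4.22]{MW} by comparing coefficients, which gives \eqref{Equ-epsilon} and the commutation relations. For $k\geq1$ the operator $\theta_j^k$ is a commutator, so it has trace zero. Hence $\theta_j$ is nilpotent.

Let $\Omega^\bullet$ be the continuous de Rham complex of $\cA_n^1$ over $Q$. Integration of divided powers is bounded, so $Q\to\Omega^\bullet$ is a continuous homotopy equivalence. The invariant forms $d\xi_j/(1-a\xi_0)$ are a basis of $\Omega^1$. So for a representation $H'$ of $G_n$, the complex $H'\otimes\Omega^\bullet$ is a split resolution by coinduced representations. Its invariants compute the cohomology of $H'$, and they form the Chevalley--Eilenberg complex of $\operatorname{Lie}G_n$. This is compatible with restriction to $G_m$, and $\operatorname{Lie}G_m=\operatorname{Lie}G_n$. Thus the functor preserves cohomology, and in particular it is fully faithful.

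The maps $\cA_n^k\to\cA_m^k$ are injective. So $(H,\varepsilon)$ is in the essential image exactly when $\varepsilon$ has coefficients in $\cA_n^1$. Since the $\theta_j$ are nilpotent, this means that
\begin{equation}\label{Equ-Convergence}
\lim_{k\to\infty}\prod_{i=0}^{k-1}p^n(\phi+ia)=0.
\end{equation}
If an eigenvalue $\lambda$ of $-\phi/a$ at some point lies outside $\bZ+(p^na)^{-1}\mathfrak m_C$, then $|p^na(i-\lambda)|\geq1$ for all $i$, and \eqref{Equ-Convergence} fails.

Conversely, suppose that all eigenvalues lie in this set. Put $\psi=\prod_{i=0}^{p-1}p^n(\phi+ia)$. At every classical point its eigenvalues lie in $\mathfrak m_C$. By the maximum principle and the Cayley--Hamilton theorem, $\psi$ is topologically nilpotent. The ring $\cO_K[p^n\phi]$ is finite over $\cO_K[\psi]$, hence bounded. The $k$-th product in \eqref{Equ-Convergence} lies in the ideal $(p,\psi)^{\lfloor k/p\rfloor}$ of this ring, so \eqref{Equ-Convergence} holds.
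\end{proof}

\subsection{Proof of Theorem \ref{Thm-Level}}
It remains to identify the eigenvalues of $-\phi/a$. At level $0$ the next lemma is contained in a theorem of Gao, see \cite[\S7.2]{MW}.

\begin{lem}\label{Lem-Weights}
Let $\bM$ be a crystal of level $m$, and let $(H,\varepsilon)$ be its image under \eqref{Equ-Vertex} for $Q=R'$. Let $x:R'\to\overline K$ be a $K$-algebra map. The Sen weights of $\Res(\bM)$ at the corresponding point of $X$ are the eigenvalues of $-\phi/a$ on $H\otimes_x\overline K$.
\end{lem}
\begin{proof}
Extend the $p^m$-th roots of $\pi$ and $x(T_j)$ given by $x$ to compatible systems. Their Teichm\"uller lifts define a morphism $\iota:A\to\Ainf(\cO_C)$. Let $K'$ be a finite extension of $K$ containing $x(R')$. For $g\in G_{K'}$, the pair $(\iota,g\iota)$ defines a point $\xi(g)\in G_m(C)$, and $g$ acts on the fiber $H\otimes_xC$ by the cocycle $\varepsilon(\xi(g))$.

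We have $E(u_1)\equiv E(u)(1-a\xi_0)$ modulo $E(u)^2$. Moreover $\iota(E(u))$ is a basis of $\operatorname{gr}^1\mathbf B_{\rm dR}^+\cong C(1)$. So there is $\beta\in C^\times$ with
\[1-a\xi_0(g)=\chi(g)\,g(\beta)/\beta,\]
where $\chi$ is the cyclotomic character.

Sen weights do not change when we enlarge $K'$. By Lie's theorem, we may assume that in some $K'$-basis $\phi$ is upper triangular and the $\theta_j$ are strictly upper triangular. By \eqref{Equ-epsilon}, the fiber is then a successive extension of lines with cocycles $(1-a\xi_0(g))^\lambda$, where $\lambda$ runs over the eigenvalues of $-\phi/a$. Enlarging $K'$ again and dividing $\beta$ by an element of $K'$, we may assume that $\beta$ and $\chi(G_{K'})$ are as close to $1$ as we like. The cocycle is then $\chi(g)^\lambda g(\beta^\lambda)/\beta^\lambda$, which has Sen weight $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Level}]
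Stratifications satisfy descent along the finite \'etale cover $R\to R'$, and their cohomology commutes with this base change. Apply \eqref{Equ-Vertex} and Lemma \ref{Lem-Group} to the tensor powers of $R'$ over $R$. It follows that $\Vect((\fX)_\Prism,\cB_n)\to\Vect((\fX)_\Prism,\cB_m)$ is fully faithful and preserves cohomology, and that membership in its essential image can be tested over $R'$. By Lemma \ref{Lem-Weights}, this image consists of the $\bM$ for which all Sen weights of $\Res(\bM)$ lie in $\bZ+(p^na)^{-1}\mathfrak m_C$. Pass to the colimit over $m$ and apply Theorem \ref{Thm-Global}.
\end{proof}

\end{document}
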